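\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Birkhoff spectrum for surface diffeomorphisms]{Birkhoff spectrum for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C45, 37D25, 37E30}

\begin{abstract}
For an arbitrary $C^\infty$ diffeomorphism of a closed surface, we express the Hausdorff dimension of the set of points with a prescribed Birkhoff average and positive upper Lyapunov exponent in terms of the entropy and Lyapunov exponents of ergodic measures. It follows that an SRB measure exists if and only if, for some $\chi>0$, the points with upper exponent larger than $\chi$ form a set of Hausdorff dimension two. For real H\'enon maps of maximal entropy, of any degree and Jacobian, we obtain the entire Birkhoff spectrum on unstable manifolds with no condition on exponents.
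\end{abstract}

\maketitle

\section{Introduction}

A basic task of multifractal analysis is to measure the set of orbits along which an observable has a prescribed time average. For a horseshoe on a surface the answer is a conditional variational principle. Along unstable curves, the Hausdorff dimension of this set is the largest ratio of entropy to Lyapunov exponent among the invariant measures with the prescribed mean. Tangencies between stable and unstable manifolds destroy the tools behind this answer: finite Markov partitions, invariant foliations and bounded distortion.

We prove such a formula for every $C^\infty$ diffeomorphism of a closed surface. Nothing is assumed about hyperbolicity, dissipation or the tangencies. The only restriction is that we count points with positive upper Lyapunov exponent. The exponent need not exist as a limit.

Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian surface $M$, and let $\varphi$ be a continuous function from $M$ to a Banach space. Put $S_n\varphi=\sum_{i=0}^{n-1}\varphi\circ f^i$ and
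$$X_\varphi(\beta)=\Big\{x\in M\colon \lim_{n\to\infty}\frac1nS_n\varphi(x)=\beta\Big\}.$$
By a \emph{curve} we mean a compact embedded $C^\infty$ arc. For $x\in M$ and a curve $\gamma$ through $x$, set
$$\bar\lambda(x)=\limsup_{n\to\infty}\frac1n\log\|D_xf^n\|,\qquad
\bar\lambda_\gamma(x)=\limsup_{n\to\infty}\frac1n\log\|D_xf^n|T_x\gamma\|.$$
We study the sets
$$X^+_\varphi(\beta)=\{x\in X_\varphi(\beta)\colon\bar\lambda(x)>0\},\qquad
X^\gamma_\varphi(\beta)=\{x\in \gamma\cap X_\varphi(\beta)\colon\bar\lambda_\gamma(x)>0\}.$$
Write $\mathcal M^+(f)$ for the set of ergodic invariant probability measures $\mu$ with entropy $h(\mu)>0$, and $\lambda(\mu)$ for the largest Lyapunov exponent of $\mu$. Define
$$F_\varphi(\beta)=\lim_{\chi\to0}\lim_{\eps\to0}\sup\left\{\frac{h(\mu)}{\lambda(\mu)}\colon \mu\in\mathcal M^+(f),\ \lambda(\mu)\geq\chi,\ \Big\|\int\varphi\, d\mu-\beta\Big\|<\eps\right\},$$
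with the conventions $\sup\emptyset=0$ and $\dim_H\emptyset=0$.

\begin{theorema}
For all $f$, $\varphi$ and $\beta$ as above, the following holds.
\begin{itemize}
\item[(a)] $\sup_\gamma\dim_HX^\gamma_\varphi(\beta)=F_\varphi(\beta)$, where $\gamma$ runs over all curves. If $f$ is topologically transitive and $p$ is a periodic saddle with a transverse homoclinic point, then the supremum is attained by every curve having a transverse intersection with $W^s(p)$.
\item[(b)] If $F_\varphi(\beta)>0$, then
$$\dim_HX^+_\varphi(\beta)=1+F_\varphi(\beta).$$
If $F_\varphi(\beta)=0$, then $\dim_HX^+_\varphi(\beta)\leq1$.
\end{itemize}
\end{theorema}

The basin of a sink shows that the condition on the exponent cannot be dropped. A map with two unrelated horseshoes shows that the measures must be ergodic.

The theorem has content already for $\varphi=0$. Recall that an \emph{SRB measure} is an ergodic measure with $h(\mu)=\lambda(\mu)>0$.

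\begin{cor}\label{srb}
{\rm(a)} If $f$ has positive topological entropy, then
$$\dim_H\{\bar\lambda>0\}=1+\sup\{h(\mu)/\lambda(\mu)\colon\mu\in\mathcal M^+(f)\}.$$
Otherwise $\dim_H\{\bar\lambda>0\}\leq1$.

{\rm(b)} The map $f$ has an SRB measure if and only if $\dim_H\{\bar\lambda>\chi\}=2$ for some $\chi>0$.
\end{cor}

Part (a) extends the formula of McCluskey and Manning \cite{MM} for basic sets. Part (b) strengthens the existence theorem of Burguet \cite{Bur24} (see also \cite{BCS3}), which settled Viana's conjecture for smooth surface diffeomorphisms: positive area is replaced by full dimension. The next corollary extends Manning's formula for generic points \cite{Man}.

\begin{cor}\label{generic}
Let $\mu\in\mathcal M^+(f)$. The set of points $x$ with $\bar\lambda(x)>0$ whose empirical measures converge to $\mu$ has Hausdorff dimension $1+h(\mu)/\lambda(\mu)$.
\end{cor}

By a \emph{H\'enon map} we mean a finite composition $f$ of maps $(x,y)\mapsto(p_i(x)-b_iy,x)$ of $\mathbb R^2$, where $b_i\neq0$ and $p_i$ is a polynomial of degree at least two. Its degree is $d=\prod_i\deg p_i$. Let $K$ be the compact set of points with bounded orbits. In this setting $X_\varphi(\beta)$ is understood to contain only points with bounded forward orbits. We say that $f$ has \emph{maximal entropy} if $h_{\rm top}(f|K)=\log d$. This class contains the boundary of the horseshoe locus, and so the first bifurcation parameters, for every Jacobian \cite{BS04}.

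\begin{theoremb}
Let $f$ be a H\'enon map and let $\varphi$ be continuous on $\mathbb R^2$.
\begin{itemize}
\item[(a)] The conclusion of Theorem A(b) holds for $f$.
\item[(b)] If $f$ has maximal entropy, then for every periodic saddle $p$ and every $\beta$,
$$\dim_H\big(K\cap W^u(p)\cap X_\varphi(\beta)\big)=\lim_{\eps\to0}\sup\left\{\frac{h(\mu)}{\lambda(\mu)}\colon \mu\in\mathcal M^+(f),\ \Big\|\int\varphi\, d\mu-\beta\Big\|<\eps\right\}.$$
\end{itemize}
\end{theoremb}

For uniformly hyperbolic systems, formulas of this kind are classical \cite{BarSau,PesWei}. In dimension one they are known for parabolic maps \cite{JJOP}, for several classes of maps with critical points \cite{Chu,ChuTak} and, very recently, for topologically exact maps with non-flat critical points \cite{Ari}. In dimension two, parabolic horseshoes are treated in \cite{BarIom}. The work closest to ours is that of Takahasi \cite{TakB,TakL} on strongly dissipative H\'enon-like maps at the first bifurcation, where there is a single orbit of quadratic tangency. In \cite{TakB} the Birkhoff spectrum on an unstable manifold is computed wherever it exceeds $2/\log(1/b)$, with $b$ the small dissipation parameter. The maps of \cite{TakB,TakL} are only required to be $C^2$, and in that respect our results do not contain his.

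The restriction in \cite{TakB} comes from orbits which return very close to the tangency, so that their derivatives collapse. For a general map there is no critical set with which to describe such orbits, and no inducing scheme. We proceed in three steps.
\begin{itemize}
\item[(i)] The logarithm of the derivative along a curve is a Lipschitz function of time. After rescaling, it is almost linear on most short time intervals.
\item[(ii)] While the derivative stays below its past maximum, the orbit costs almost nothing in a covering of the curve. So collapses of any depth can be discarded.
\item[(iii)] Any exponentially large family of almost linear orbit segments can be closed up into a topological horseshoe, with arbitrarily small losses in entropy, exponent and Birkhoff average.
\end{itemize}
Step (iii) is the main one. No recurrence of the segments is assumed; it is obtained from the topology of the plane.

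Several ideas are borrowed. Discs bounded by stable and unstable arcs, and the use of entropy to force curves to cross them, come from Buzzi, Crovisier and Sarig \cite{BCS1}. Step (ii) is a version of their neutral blocks \cite{BCS2}, and it uses Burguet's form \cite{Bur12,Bur24} of Yomdin's theory \cite{Yom}. Horseshoes defined by the stretching of arcs are in the spirit of \cite{KenYor}. The lower estimate glues horseshoes as in \cite{Chu,GPR,TakB}. Lemma \ref{zero} rests on the quasi-expansion of Bedford and Smillie \cite{BS02}.

Sect.\ref{prelim} collects the tools, and Sect.\ref{proofs} contains the proofs of the results above.

\section{Preliminaries}\label{prelim}

Fix $L\geq1$ with $\|Df^{\pm1}\|\leq e^L$. Put $d_\ell(x,y)=\max_{0\leq k<\ell}d(f^kx,f^ky)$. A set is \emph{$(\ell,\rho)$-separated} if $d_\ell>\rho$ for each pair of distinct points in it. Replacing $\varphi$ by $\varphi-\beta$, \emph{we assume from now on that $\beta=0$.}

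\subsection{Hyperbolic measures}\label{known}
By Ruelle's inequality for $f$ and $f^{-1}$, each $\mu\in\mathcal M^+(f)$ is hyperbolic of saddle type, and $h(\mu)\leq\lambda(\mu)$. We use the following results.
\begin{itemize}
\item[(K)] (Katok; see \cite[Theorem S.5.9]{KatHas} and \cite{Gel}.) Let $\mu\in\mathcal M^+(f)$ and $\eta>0$. There is a transitive locally maximal hyperbolic set $\Lambda$ with $h_{\rm top}(f|\Lambda)>h(\mu)-\eta$, on which every invariant measure $\nu$ satisfies $|\lambda(\nu)-\lambda(\mu)|<\eta$ and $\|\int\varphi\,d\nu-\int\varphi\,d\mu\|<\eta$.
\item[(S)] \cite[Theorem 1]{BCS1}. For each $h>0$, the saddle orbits whose homoclinic class has entropy at least $h$ fall into finitely many classes for the homoclinic relation. If $f$ is transitive, then all saddle orbits whose homoclinic class has positive entropy are homoclinically related.
\item[(C)] \cite[Introduction and Theorem A]{BCS2}. Let $\mu_n$ be ergodic, with $h(\mu_n)\to h>0$ and $\lambda(\mu_n)\to\lambda$. If $h=\lambda$, then $f$ has an SRB measure. If $\mu_n$ converges to an ergodic measure $\mu$, then $h/\lambda\leq h(\mu)/\lambda(\mu)$.
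\end{itemize}
Result (C) is needed only for the corollaries.

\subsection{Quadrilaterals}
A \emph{quadrilateral} is an open disc $Q$ bounded by a Jordan curve made of two disjoint arcs in $W^s(O)$ and two disjoint arcs in $W^u(O)$, where $O$ is a saddle periodic orbit. The two pairs of arcs are denoted by $\partial^sQ$ and $\partial^uQ$. The first lemma is essentially in \cite{BCS1}.

\begin{lemma}\label{quad}
If $\mu\in\mathcal M^+(f)$, then $\mu$-almost every point lies in quadrilaterals of arbitrarily small diameter.
\end{lemma}

\begin{proof}
By Katok's closing lemma and the inclination lemma, there is a saddle orbit $O$ such that the local stable and unstable manifolds of almost every point are $C^1$ limits of arcs of $W^s(O)$ and $W^u(O)$ (see \cite[Sect.2]{BCS1}). Consider such points in a small piece of a Pesin block. In a chart, their local stable manifolds are graphs over one vertical interval, their local unstable manifolds are graphs over one horizontal interval, and each stable graph crosses each unstable graph once.

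Two stable graphs are equal or disjoint, so all but countably many of them are accumulated from both sides by others. Each has measure zero, because its iterates shrink and $\mu$ has no atoms. The same holds for the unstable graphs. Hence almost every point of the piece is interior to arbitrarily small discs bounded by two graphs of each kind. Replace these four graphs by nearby arcs of $W^s(O)$ and $W^u(O)$.
\end{proof}

The next lemma says that finitely many quadrilaterals detect every exponentially large family of orbits.

\begin{lemma}\label{gate}
For all $\rho,h_0>0$ there are quadrilaterals $Q_1,\ldots,Q_S$ and $\zeta>0$ with the following property. If $\ell$ is large and $\mathcal A$ is an $(\ell,\rho)$-separated set with more than $e^{h_0\ell}$ points, then there are $y,y'\in\mathcal A$, $k\in[0,\ell)$ and $i$ such that
$$B(f^ky,\zeta)\subset Q_i\quad\text{and}\quad B(f^ky',\zeta)\cap Q_i=\emptyset.$$
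\end{lemma}

\begin{proof}
Cover $M$ by $D$ sets of diameter at most $\rho$, and fix $\tau>0$ with $\tau(2+\log D)<h_0$. Let $Y$ be the invariant Borel set of points which lie in arbitrarily small quadrilaterals.

Let $\mu$ be any invariant probability measure. By Lemma \ref{quad}, its restriction to $M\setminus Y$ has zero entropy. So there are $N>1/\tau$ and an open set $Z$ with $\mu(M\setminus(Y\cup Z))<\tau/2$, such that $Z$ is a union of at most $e^{\tau N}$ sets of $d_N$-diameter at most $\rho$. Choose finitely many triples of open sets $Q'\Subset Q\Subset Q^+$ such that $Q$ is a quadrilateral, $Q^+$ has $d_N$-diameter at most $\rho$, and the sets $Q'$ cover $Y$ up to measure less than $\tau/2$. Then $W=Z\cup\bigcup Q'$ is open and $\mu(W)>1-\tau$.

The condition $\nu(W)>1-\tau$ is open in the space of probability measures $\nu$. By compactness, there are finitely many of these sets $W$ such that, for large $\ell$, every orbit segment of length $\ell$ spends time less than $\tau\ell$ outside one of them. Let $Q_1,\ldots,Q_S$ be all the quadrilaterals involved. Take $\zeta$ so that in each triple the $\zeta$-neighborhoods of $Q'$ and $Q$ lie in $Q$ and $Q^+$ respectively.

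Suppose that the conclusion fails for $\mathcal A$. To each $y\in\mathcal A$ assign:
\begin{itemize}
\item a set $W$ as above, with its integer $N$;
\item a residue class modulo $N$ containing at most $\tau\ell/N$ times $k\in[0,\ell)$ with $f^ky\notin W$;
\item the set of these times, which we call bad.
\end{itemize}
This divides $\mathcal A$ into $O(e^{\tau\ell})$ classes. Fix a class $\mathcal A'$ and a time $k$ in its residue class which is not bad. If $f^k\mathcal A'$ meets some $Q'$, then $f^k\mathcal A'\subset Q^+$, since the conclusion fails. Otherwise $f^k\mathcal A'\subset Z$. In both cases $f^k\mathcal A'$ is covered by $e^{\tau N}$ sets of $d_N$-diameter at most $\rho$. At a bad time, and at time zero, $D^N$ such sets suffice. Therefore $\#\mathcal A'=O(e^{\tau\ell}D^{\tau\ell})$, and $\#\mathcal A<e^{h_0\ell}$ for large $\ell$. This is a contradiction.
\end{proof}

\subsection{Crossing arcs}
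A \emph{box} is an embedded closed rectangle. An arc in a box is \emph{horizontal} if it joins the left and right sides, and \emph{vertical} if it joins the top and bottom. A horizontal and a vertical arc always meet. Conversely, a compact set which meets every vertical arc contains a continuum in the box joining the left and right sides. We use this standard fact in the following form, and also with the two directions exchanged.
\begin{itemize}
\item[(D)] If a finite disjoint union of arcs meets every vertical arc of a box, then it contains a horizontal arc of the box.
\end{itemize}

\subsection{Almost linear orbit segments}
For a unit vector $v\in T_xM$ put
$$u_k=\log|D_xf^kv|,\qquad w_k=\log|\det D_xf^k|-u_k.$$
Both sequences have increments bounded by $L$. For $\alpha=(\alpha_1,\alpha_2)\in\mathbb R^2$, let $E_m(\alpha,\eps)$ be the set of $x\in M$ for which some $v$ satisfies
$$|u_k-k\alpha_1|\leq\eps m,\quad |w_k-k\alpha_2|\leq\eps m,\quad\|S_k\varphi(x)\|\leq\eps m\qquad(0\leq k\leq m).$$
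If $0\leq k<k+\ell\leq m$, then $f^kE_m(\alpha,\eps)\subset E_\ell(\alpha,2\eps m/\ell)$.

Let $\mathcal U$ be a finite open cover of $M$. For $E\subset M$ and a finite set $I$ of integers, let $\mathcal N(E,I)$ be the least number of elements of $\bigvee_{k\in I}f^{-k}\mathcal U$ needed to cover $E$. It is subadditive in $E$ and submultiplicative in $I$. Define
$$H_{\mathcal U}(\alpha)=\lim_{\eps\to0}\limsup_{m\to\infty}\frac1m\log^+\mathcal N\big(E_m(\alpha,\eps),[0,m)\big).$$

Along these segments we construct a finite-time version of Pesin charts. Set $A={\rm diag}(e^{\alpha_1},e^{\alpha_2})$. The estimates below hold on any fixed bounded subset of $\mathbb R^2$ once $m$ is large, uniformly in $x$ and $k$.

\begin{lemma}\label{charts}
Fix $\alpha$ and $\eps>0$. Each $x\in E_m(\alpha,\eps)$ has charts $\Psi_k=\Psi_{k,x}$, $0\leq k\leq m$, with $\Psi_k(0)=f^kx$ and the following properties.
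\begin{itemize}
\item[(a)] $\|D\Psi_k\|\leq2e^{-6\eps m}$ and $\|(D\Psi_k)^{-1}\|\leq2e^{11\eps m}$.
\item[(b)] The map $\Psi_{k+1}^{-1}f\Psi_k$ and its inverse are $O(e^{-\eps m})$-close to $A$ and $A^{-1}$ in the $C^1$ topology.
\item[(c)] For each $k$, the set $E_m(\alpha,\eps)$ splits into at most $e^{80\eps m}$ classes, such that $\Psi_{k,x}^{-1}\Psi_{k,x'}$ is $O(e^{-\eps m})$-close to the identity in the $C^1$ topology whenever $x,x'$ are in one class.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e_k=D_xf^kv/|D_xf^kv|$. Choose unit normals $e_k^\perp$ so that the $e_{k+1}^\perp$-component of $Dfe_k^\perp$ is positive; it then equals $e^{w_{k+1}-w_k}$. Let $L_k\colon\mathbb R^2\to T_{f^kx}M$ send the standard basis to
$$e^{u_k-k\alpha_1}e_k,\qquad e^{-3\eps m}e^{w_k-k\alpha_2}e_k^\perp.$$
Then $\|L_k\|\leq e^{\eps m}$ and $\|L_k^{-1}\|\leq e^{4\eps m}$. The matrix $L_{k+1}^{-1}DfL_k$ differs from $A$ only in its upper right entry, which has modulus at most $e^{L-\eps m}$.

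Put $\Psi_k(\xi)=\exp_{f^kx}(e^{-7\eps m}L_k\xi)$. Then (a) holds. The maps in (b) have second derivatives $O(e^{(4+2-7)\eps m})$, which gives (b). For (c), use a fixed finite atlas to prescribe the two coordinates of $f^kx$ and the four entries of $L_k$ up to $e^{-12\eps m}$. There are $O(e^{(24+52)\eps m})$ possibilities.
\end{proof}

\begin{lemma}\label{degenerate}
If $\alpha_1,\alpha_2\leq0$, or if $\alpha_1,\alpha_2\geq0$, then $H_{\mathcal U}(\alpha)=0$.
\end{lemma}

\begin{proof}
In the first case the maps $\Psi_{k+1}^{-1}f\Psi_k$ fix the origin and have Lipschitz constant $1+O(e^{-\eps m})$. So they keep the unit disc inside the disc of radius two for $m$ steps. Hence all points within $e^{-12\eps m}$ of $x\in E_m(\alpha,\eps)$ stay within $o(1)$ of its orbit up to time $m$. This gives $\mathcal N(E_m(\alpha,\eps),[0,m))=O(e^{24\eps m})$. In the second case apply the same argument to $f^{-1}$, starting from $f^mx$.
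\end{proof}

\subsection{Subdivision of curves}
The next lemma is a variant of Burguet's reparametrization lemma \cite{Bur12,Bur24}. We include a proof.

\begin{lemma}\label{tree}
Let $\sigma\colon[0,1]\to M$ be a $C^\infty$ immersion and let $\eta>0$. There are $N\geq1$, $\rho>0$ and successively finer finite partitions $\mathcal P_0,\mathcal P_1,\ldots$ of $[0,1]$ into intervals, with the following properties. Call $\omega\in\mathcal P_j$ \emph{long} if $|\omega|\,|(f^{jN}\sigma)'|\geq\rho/3$ throughout $\omega$, and \emph{short} otherwise.
\begin{itemize}
\item[(a)] $|\omega|\,|(f^{jN}\sigma)'|\leq\rho$ throughout each $\omega\in\mathcal P_j$.
\item[(b)] Each element of $\mathcal P_{j-1}$ contains at most $e^{\eta N}$ short elements of $\mathcal P_j$.
\item[(c)] If $Y\subset M$ has diameter at most $\rho$, then each element of $\mathcal P_{j-1}$ contains at most $e^{\eta N}$ elements of $\mathcal P_j$ whose image under $f^{jN}\sigma$ meets $Y$.
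\end{itemize}
\end{lemma}

\begin{proof}
Embed $M$ isometrically in a Euclidean space and fix an integer $r>1+4L/\eta$. Call a map $c$ from an interval $I$ to $M$ \emph{straight} if
$$|I|^{s-1}\sup|c^{(s)}|\leq\tfrac14\inf|c'|\qquad(2\leq s\leq r),$$
and call $|I|\sup|c'|$ its \emph{size}. Restrictions of a straight map are straight. A straight map satisfies
\begin{equation}\label{straight}
\sup|c'|\leq\tfrac54\inf|c'|,\qquad|c(s)-c(s')|\geq\tfrac34|s-s'|\inf|c'|.
\end{equation}
We construct $\mathcal P_j$ so that $f^{jN}\sigma$ is straight and of size at most $\rho$ on each element. For $\mathcal P_0$, any sufficiently fine partition works.

Put $\Lambda=e^{LN}$. Let $c$ be the restriction of $f^{(j-1)N}\sigma$ to an element of $\mathcal P_{j-1}$, affinely parametrized by $[0,1]$. Put $a=\inf|c'|\leq\rho$ and $v=(f^Nc)'$. Then $a/\Lambda\leq|v|\leq\frac54a\Lambda$. Extend $f^N$ near $M$ by composing it with the nearest point projection. The chain rule gives
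$$|v^{(r-1)}|\leq\tfrac14\Lambda a+C_{r,N}a^2\leq\Lambda a,$$
provided $\rho$ is small in terms of $r$, $N$ and $f$.

Cut $[0,1]$ into $\lceil(4\Lambda^2)^{1/(r-1)}\rceil$ equal intervals $I$. On each of them the Taylor polynomial $\Pi$ of $v$ of order $r-2$ satisfies
$$|I|^s|(v-\Pi)^{(s)}|\leq\tfrac14\inf|v|\qquad(0\leq s\leq r-1).$$
In particular $\frac34|v|\leq|\Pi|\leq\frac54|v|$. The polynomial $|\Pi|^2$ has at most $2r$ intervals of monotonicity. So $I$ splits into at most $C_rLN$ intervals $I'$ on which $\sup|\Pi|\leq2\inf|\Pi|$. By Markov's inequality for polynomials,
$$|I'|^s\sup_{I'}|v^{(s)}|\leq C_r\inf_{I'}|v|\qquad(1\leq s\leq r-1).$$
Cutting each $I'$ into $\lceil4C_r\rceil$ equal parts makes $f^Nc$ straight on every part. The total number of these pieces is at most $C_r'LN\Lambda^{2/(r-1)}$, which is less than $e^{\eta N}/5$ if $N$ is large.

Finally, cut each piece of size $z>\rho$ into $\lceil z/\rho\rceil$ equal parts. This defines $\mathcal P_j$. By \eqref{straight} these last parts are long, and among those coming from one piece at most five have an image which meets $Y$.
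\end{proof}

\section{Proof of the theorems}\label{proofs}

\subsection{Outline}
Recall that $\beta=0$. For $t\geq0$ define a pressure by
$$P(t)=\lim_{\eps\to0}\sup\left(\{0\}\cup\Big\{h(\mu)-t\lambda(\mu)\colon\mu\in\mathcal M^+(f),\ \Big\|\int\varphi\,d\mu\Big\|<\eps\Big\}\right).$$
Then
\begin{equation}\label{bowen}
P(t)=0\quad\text{for every }t>F_\varphi(0).
\end{equation}
Indeed, if $P(t)>0$, there are $\mu_n\in\mathcal M^+(f)$ with $\int\varphi\,d\mu_n\to0$ and $h(\mu_n)-t\lambda(\mu_n)\geq P(t)/2$. They satisfy $\lambda(\mu_n)\geq P(t)/2$ and $h(\mu_n)/\lambda(\mu_n)\geq t$, so that $F_\varphi(0)\geq t$.

The lower estimate is proved in Sect.\ref{lower}. In Sect.\ref{closing} we close up almost linear segments and bound $H_{\mathcal U}$ in terms of $P$. In Sect.\ref{upper} we turn this into an upper estimate for the dimension. Theorem A and the corollaries follow in Sect.\ref{end}, and Theorem B in Sect.\ref{henon}.

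\subsection{Lower estimate}\label{lower}

\begin{prop}\label{low}
Let $\mu_n\in\mathcal M^+(f)$ satisfy $\int\varphi\,d\mu_n\to0$, $h(\mu_n)\to h>0$ and $\lambda(\mu_n)\to\lambda$. There is a saddle orbit $O$, whose homoclinic class has positive entropy, such that
$$\dim_H\Big\{x\in\gamma\cap X_\varphi(0)\colon\lim_{k\to\infty}\frac1k\log\|D_xf^k|T_x\gamma\|=\lambda\Big\}\geq\frac h\lambda$$
for every curve $\gamma$ having a transverse intersection with $W^s(O)$. The mean of $\varphi$ on $O$ can be taken arbitrarily small. Moreover,
$$\dim_H\{x\in X_\varphi(0)\colon\bar\lambda(x)\geq\lambda\}\geq1+h/\lambda.$$
\end{prop}

\begin{proof}
By (K), after passing to a subsequence, there are transitive locally maximal hyperbolic sets $\Lambda_n$ of entropy larger than $h-1/n$, on which all invariant measures $\nu$ satisfy $|\lambda(\nu)-\lambda|<1/n$ and $\|\int\varphi\,d\nu\|<1/n$. Pick periodic points $z_n\in\Lambda_n$. By (S) we may assume that their orbits are homoclinically related to one another. Let $O$ be any one of these orbits.

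Let $\mathcal C_n$ be a small $C^1$ neighborhood of a short unstable arc centered at $z_n$. If $q$ is a large multiple of the period of $z_n$, then $f^q$ has at least $e^{(h-2/n)q}$ fixed points in $\Lambda_n$ in any prescribed neighborhood of $z_n$. Apply the graph transform along their orbits. We obtain $q_n\geq1$ and $\rho_n>0$ such that each $c\in\mathcal C_n$ contains $\lceil e^{(h-2/n)q_n}\rceil$ subarcs $c'$, at mutual distance at least $\rho_n$ along $c$, with $f^{q_n}c'\in\mathcal C_n$ and
$$\big|\log\|D_xf^{q_n}|T_xc\|-\lambda q_n\big|\leq2q_n/n,\qquad\|S_{q_n}\varphi(x)\|\leq2q_n/n\qquad(x\in c').$$
By the inclination lemma, there is $T_n$ such that each $c\in\mathcal C_n$ has a subarc whose $f^{T_n}$-image belongs to $\mathcal C_{n+1}$. For the same reason, some iterate of a subarc of $\gamma$ belongs to $\mathcal C_1$.

Choose integers $k_n$ with $k_nq_n\geq n(T_n+q_{n+1}+|\log\rho_{n+1}|)$. Starting from that subarc, perform $k_1$ branching steps of length $q_1$, one transition of length $T_1$, then $k_2$ branching steps of length $q_2$, and so on. Let $\tau_i$ be the time at which the $i$-th step ends. Then $\tau_{i+1}/\tau_i\to1$, and the transitions occupy a set of times of density zero. So every point of the resulting Cantor set in $\gamma$ belongs to $X_\varphi(0)$ and has exponent $\lambda$ along $\gamma$.

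Distribute unit mass equally at each branching. An arc of level $i$ has mass at most $e^{-h\tau_i+o(\tau_i)}$, and distinct arcs of level $i$ are at distance at least $e^{-\lambda\tau_i-o(\tau_i)}$. The mass distribution principle gives the first assertion.

For the last assertion, apply the first one to a family of parallel segments in a chart, all transverse to a local stable manifold of $O$. A planar set which meets each of these segments in dimension at least $h/\lambda$ has dimension at least $1+h/\lambda$ \cite[Theorem 7.7]{Mat}.
\end{proof}

\subsection{Closing up almost linear segments}\label{closing}

\begin{prop}\label{close}
Let $\mathcal U$ be a finite open cover and let $\alpha_1\geq0$. Then
$$H_{\mathcal U}(\alpha)\leq t\alpha_1+P(t)\quad\text{for every }t\geq0.$$
\end{prop}

\begin{proof}
We may assume that $h=H_{\mathcal U}(\alpha)>0$. Then $\alpha_1>0>\alpha_2$ by Lemma \ref{degenerate}. It suffices to find ergodic measures $\mu$ with
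\begin{equation}\label{goal}
h(\mu)\geq h-o(1),\qquad\lambda(\mu)\leq\alpha_1+o(1),\qquad\Big\|\int\varphi\,d\mu\Big\|=o(1),
\end{equation}
where the errors are as small as we wish.

Choose $\rho>0$ so that each closed ball of radius $\rho$ lies in an element of $\mathcal U$. Apply Lemma \ref{gate} with this $\rho$ and $h_0=h/2$, and get $Q_1,\ldots,Q_S$ and $\zeta$. These objects are fixed from now on. Let $0<\eta<\min\{1,h/2\}$, let $J'>5$ be an integer, and put $J=SJ'+1$ and $\delta=\eta/(4J)$.

\medskip
\noindent\emph{Step 1: a chain of boxes.}
Take $\eps>0$ so small that $320J^2\eps\leq\eta$ and, for all large $\ell$,
\begin{equation}\label{block}
\mathcal N\big(E_\ell(\alpha,2J\eps),[0,\ell)\big)\leq e^{(h+\delta)\ell}.
\end{equation}
The number $H_{\mathcal U}(\alpha)$ is unchanged if $m$ is restricted to multiples of $J$ in its definition. So there are arbitrarily large $\ell$ such that $m=J\ell$ satisfies $\mathcal N(E_m(\alpha,\eps),[0,m))\geq e^{(h-\delta)m}$. Below, $\ell$ is large in terms of all the previous choices.

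Apply Lemma \ref{charts}(c) at the times $0,\ell,\ldots,J\ell$. We get a set $E\subset E_m(\alpha,\eps)$, contained in a single class at each of these times, with
$$\mathcal N(E,[0,m))\geq e^{(h-\delta-160J\eps)m}.$$
By \eqref{block} and submultiplicativity, for each $0\leq j<J$,
$$\frac1\ell\log\mathcal N\big(E,[j\ell,(j+1)\ell)\big)\geq J(h-\delta-160J\eps)-(J-1)(h+\delta)\geq h-\eta.$$
Hence $f^{j\ell}E$ contains an $(\ell,\rho)$-separated set $\mathcal A_j$ with $\#\mathcal A_j\geq e^{(h-\eta)\ell}$.

Fix $x_0\in E$ and put $\Phi_j=\Psi_{j\ell,x_0}$ and $B_j=\Phi_j([-1,1]^2)$. To $y=f^{j\ell}x\in\mathcal A_j$ associate the $\ell+1$ charts
$$\Phi_j,\ \Psi_{j\ell+1,x},\ \ldots,\ \Psi_{(j+1)\ell-1,x},\ \Phi_{j+1}.$$
Between consecutive charts, $f$ is $o(1)$-close to $A$ in the $C^1$ topology. The \emph{tube} $\mathcal T(y)$ is the compact set of points $z$ such that, for each $0\leq k\leq\ell$, the point $f^kz$ lies in the image of $[-1,1]^2$ under the $k$-th chart. By Lemma \ref{charts} and the uniform continuity of $\varphi$, each $z\in\mathcal T(y)$ satisfies
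\begin{equation}\label{tube}
\max_{0\leq k\leq\ell}d(f^kz,f^ky)=o(1),\qquad\|D_zf^\ell\|\leq e^{(\alpha_1+\eta)\ell},\qquad\|S_\ell\varphi(z)\|\leq\eta\ell.
\end{equation}

Fix a small $\tau>0$, depending only on $\alpha$. An arc is \emph{almost horizontal} for $B_j$ if, in the chart $\Phi_j$, it lies in $[-1-\tau,1+\tau]^2$ and its endpoints are within $\tau$ of the left and right sides respectively. \emph{Almost vertical} arcs are defined in the same way. Since $A$ expands the first coordinate and contracts the second, induction along the charts gives the following for each $y\in\mathcal A_j$.
\begin{itemize}
\item[(H)] If $c$ is almost horizontal for $B_j$, then $f^\ell c$ contains a horizontal arc of $B_{j+1}$. If $c$ is horizontal, this arc can be chosen in $f^\ell\mathcal T(y)$.
\item[(V)] If $c$ is almost vertical for $B_{j+1}$, then $f^{-\ell}c$ contains a vertical arc of $B_j$. If $c$ is vertical, this arc can be chosen in $\mathcal T(y)$.
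\end{itemize}

\medskip
\noindent\emph{Step 2: invariant manifolds cross the boxes.}
Apply Lemma \ref{gate} to $\mathcal A_j$. By \eqref{tube}, there are $y_j,y_j'\in\mathcal A_j$, a time $k_j\in[0,\ell)$ and a quadrilateral $Q(j)\in\{Q_1,\ldots,Q_S\}$ with
\begin{equation}\label{inout}
f^{k_j}\mathcal T(y_j)\subset Q(j),\qquad f^{k_j}\mathcal T(y_j')\cap Q(j)=\emptyset.
\end{equation}
Among the $S+1$ indices $0,J',\ldots,SJ'$ there are two, $j<j'$, with $Q(j)=Q(j')$. Call this quadrilateral $Q$. We claim that
\begin{itemize}
\item $f^{2\ell-k_j}\partial^uQ$ contains a horizontal arc of $B_{j+2}$;
\item $f^{-\ell-k_{j'}}\partial^sQ$ contains a vertical arc of $B_{j'-1}$.
\end{itemize}

The maps $f^i$, $i\geq0$, are equicontinuous on $\partial^sQ$. So the $(\ell,\rho/2)$-separated subsets of $f^{\ell-k_j}\partial^sQ$ have cardinality bounded independently of $\ell$. Hence some $y\in\mathcal A_{j+1}$ has a tube disjoint from $f^{\ell-k_j}\partial^sQ$.

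Let $c$ be any vertical arc of $B_{j+2}$. By (V), $f^{-\ell}c$ contains a vertical arc $c'\subset\mathcal T(y)$ of $B_{j+1}$. By (V) again, $f^{-\ell}c'$ meets both $\mathcal T(y_j)$ and $\mathcal T(y_j')$. By \eqref{inout}, the connected set $f^{k_j-\ell}c'$ meets $\partial Q$. It misses $\partial^sQ$ by the choice of $y$, so it meets $\partial^uQ$. Thus $f^{2\ell-k_j}\partial^uQ$ meets every vertical arc of $B_{j+2}$, and (D) gives the first claim.

The second claim is symmetric. Choose $y\in\mathcal A_{j'-1}$ with $f^\ell\mathcal T(y)$ disjoint from $f^{-k_{j'}}\partial^uQ$. By (H) and \eqref{inout}, every horizontal arc of $B_{j'-1}$ meets $f^{-\ell-k_{j'}}\partial^sQ$. Now apply (D).

\medskip
\noindent\emph{Step 3: the return.}
We show that there is a time $T\leq C_1\ell$, with $C_1$ depending only on $L$ and $Q_1,\ldots,Q_S$, such that
\begin{itemize}
\item[(R)] for each horizontal arc $c$ of $B_{j'-2}$, the arc $f^Tc$ contains a horizontal arc of $B_{j+3}$.
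\end{itemize}

Let $p$ be a point of the saddle orbit associated with $Q$. There are a multiple $\pi$ of its period, a number $\kappa>1$ and smooth coordinates near $p$ in which
$$f^\pi(\xi)=(g_1(\xi)\xi_1,\,g_2(\xi)\xi_2),\qquad g_1\geq\kappa,\quad0<g_2\leq1/\kappa\quad\text{on }[-1,1]^2.$$
These data are chosen once for each of the $S$ quadrilaterals. A bounded number of iterates carries a side of $Q$ into an axis. So Step 2 provides intervals $I^u,I^s\subset[-1,1]$ and times $0\leq n,n'\leq3\ell$, such that $f^n(I^u\times\{0\})$ is horizontal in $B_{j+2}$ and $f^{-n'}(\{0\}\times I^s)$ is vertical in $B_{j'-1}$. Put
$$\theta=e^{-5L\ell},\qquad R^u=I^u\times[-\theta,\theta],\qquad R^s=[-\theta,\theta]\times I^s.$$
By Lemma \ref{charts}(a), a displacement of size $\theta$, transported by $f^n$ or $f^{-n'}$ and read in the corresponding chart, has size $O(\theta e^{3L\ell+11\eps m})=o(1)$. Therefore $f^n$ sends the horizontal arcs of $R^u$ to almost horizontal arcs for $B_{j+2}$. Likewise $f^{-n'}$ sends the vertical arcs of $R^s$ to almost vertical arcs for $B_{j'-1}$.

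Let $c$ be horizontal in $B_{j'-2}$. By (V), the $f^{-n'-\ell}$-image of any vertical arc of $R^s$ contains a vertical arc of $B_{j'-2}$, and so meets $c$. By (D), $f^{\ell+n'}c$ contains a horizontal arc $c_1$ of $R^s$.

By induction on $i$, the arc $f^{\pi i}c_1$ has a subarc in $[-1,1]\times[-\kappa^{-i},\kappa^{-i}]$ which joins the two lines $\xi_1=\pm\min\{1,\kappa^i\theta\}$. For $i=\lceil5L\ell/\log\kappa\rceil$, it contains a horizontal arc $c_2$ of $R^u$. By (H), $f^{n+\ell}c_2$ contains a horizontal arc of $B_{j+3}$. This proves (R) with $T=2\ell+n+n'+\pi i$.

\medskip
\noindent\emph{Step 4: the measure.}
Put $b=j'-j-5\geq J'-5$ and $q=b\ell+T$. Let $X$ be the compact set of points $z$ such that
$$f^{iq+a\ell}z\in\bigcup_{y\in\mathcal A_{j+3+a}}\mathcal T(y)\qquad\text{for all }i\geq0\text{ and }0\leq a<b.$$
Then $f^qX\subset X$. By (H) and (R), every infinite sequence of choices of these tubes is followed by some point of $X$; take the intersection of the nested subarcs of a horizontal arc of $B_{j+3}$. By \eqref{tube}, different choices give orbits which are $\rho/2$ apart at some time in the corresponding block. Hence $h_{\rm top}(f^q|X)\geq(h-\eta)b\ell$.

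The variational principle gives an ergodic $f^q$-invariant measure $\nu$ on $X$ with entropy at least $(h-2\eta)b\ell$. The measure $\mu=\frac1q\sum_{k=0}^{q-1}f^k_*\nu$ is ergodic for $f$. By \eqref{tube},
$$h(\mu)\geq(h-2\eta)\Big(1-\frac Tq\Big),\quad\lambda(\mu)\leq\alpha_1+\eta+L\frac Tq,\quad\Big\|\int\varphi\,d\mu\Big\|\leq\eta+\frac Tq\sup\|\varphi\|.$$
Here $T/q\leq C_1/(J'-5)$, and $C_1$ does not depend on $\eta$ or $J'$. Letting $\eta\to0$ and $J'\to\infty$ gives \eqref{goal}.
\end{proof}

\subsection{Upper estimate}\label{upper}

\begin{prop}\label{up}
Let $t\geq0$ and $\chi>0$. For every curve $\gamma$,
$$\dim_H\{x\in\gamma\cap X_\varphi(0)\colon\bar\lambda_\gamma(x)>\chi\}\leq t+P(t)/\chi.$$
Moreover,
$$\dim_H\{x\in X_\varphi(0)\colon\bar\lambda(x)>\chi\}\leq1+t+P(t)/\chi.$$
\end{prop}

\begin{proof}
Write $P=P(t)$. Parametrize $\gamma$ by an embedding $\sigma\colon[0,1]\to M$. Fix $\eta>0$ and take $N$, $\rho$ and $\mathcal P_j$ from Lemma \ref{tree}. Let $\mathcal U$ be a finite open cover by sets of diameter at most $\rho$. Below, $n$ is a multiple of $N$.

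Let $u_k(s)$ and $w_k(s)$ be the sequences associated with the unit tangent vector of $\gamma$ at $\sigma(s)$. Let $U_{n,s}\colon[0,1]\to\mathbb R^2$ be the piecewise linear interpolation of $k/n\mapsto(u_k(s),w_k(s))/n$. It belongs to the compact set $\mathcal L$ of maps $U=(u,w)$ with $U(0)=0$ and $L$-Lipschitz coordinates. We use the maximum norm on $\mathbb R^2$. Put
$$X_n(U,\delta)=\Big\{s\in[0,1]\colon\|U_{n,s}-U\|_\infty<\delta,\ \max_{k\leq n}\|S_k\varphi(\sigma(s))\|<\delta n\Big\}.$$

\smallskip
\noindent\emph{Claim. For each $U=(u,w)\in\mathcal L$ there is $\delta\in(0,\eta)$ such that, for all large $n$, at most $\exp(n(t\max u+P+5\eta))$ elements of $\mathcal P_{n/N}$ meet $X_n(U,\delta)$.}
\smallskip

Let $u^*(a)=\max_{[0,a]}u$, and let $G$ be the closed set where $u=u^*$. At almost every $a\in G$ both $U$ and $u^*$ are differentiable, and $\alpha=U'(a)$ satisfies $\alpha_1=(u^*)'(a)\geq0$. By Proposition \ref{close}, there is $\eps>0$, depending on $a$, with
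$$\mathcal N\big(E_m(\alpha,\eps),[0,m)\big)\leq e^{(t\alpha_1+P+\eta)m}\quad\text{for all large }m.$$
Every sufficiently short interval $I=[a,a+r]$ satisfies
$$\sup_{a'\in I}|U(a')-U(a)-(a'-a)\alpha|\leq\eps r/8,\qquad t\alpha_1r\leq t|u^*(I)|+\eta r.$$
Put $k_0=\lceil na\rceil$ and $m=\lfloor n(a+r)\rfloor-k_0$. If $\delta\leq\eps r/8$ and $n$ is large, then $f^{k_0}\sigma(X_n(U,\delta))\subset E_m(\alpha,\eps)$. Consequently
\begin{equation}\label{good}
\log\mathcal N\big(\sigma(X_n(U,\delta)),\,nI\cap\mathbb Z\big)\leq n\big(t|u^*(I)|+(P+2\eta)|I|\big)+O(1).
\end{equation}

Take $\tau>0$ with $2\tau\log\#\mathcal U<\eta$. By Vitali's covering theorem, finitely many disjoint intervals $I$ of this kind cover $G$ up to measure $\tau$. Choose also a finite union $D$ of compact intervals, disjoint from $G$, which covers $[0,1]\setminus G$ up to measure $\tau$. There is $c>0$ such that $u^*-u\geq c$ on $D$. Take $\delta<\min\{\eta,c/4\}$ so small that \eqref{good} holds for all the chosen intervals.

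The numbers $|u^*(I)|$ add up to at most $\max u$. At most $2\tau n+O(1)$ times $k\leq n$ have $k/n$ neither in $D$ nor in a chosen interval, and each of them contributes a factor of at most $\#\mathcal U$. So, for large $n$, the set $X_n(U,\delta)$ is a union of at most $\exp(n(t\max u+P+3\eta))$ subsets $Y$ with the following property: $f^k\sigma(Y)$ has diameter at most $\rho$ whenever $k\leq n$ and $k/n\notin D$.

Fix such a set $Y$ and count the elements of $\mathcal P_j$ which meet it. If $jN/n\notin D$, then by Lemma \ref{tree}(c) their number is at most $e^{\eta N}$ times the corresponding number for $\mathcal P_{j-1}$.

Suppose now that $jN/n\in D$. If $s$ lies in a long element of $\mathcal P_j$, then Lemma \ref{tree}(a), applied to the larger elements containing it, gives $u_{jN}(s)\geq u_{iN}(s)-\log3$ for all $i\leq j$. Hence
$$u_{jN}(s)\geq\max_{k\leq jN}u_k(s)-LN-\log3.$$
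On the other hand, each $s\in Y$ satisfies $u_{jN}(s)\leq\max_{k\leq jN}u_k(s)-cn/2$. So for large $n$, all the elements of $\mathcal P_j$ which meet $Y$ are short, and Lemma \ref{tree}(b) gives the same factor $e^{\eta N}$. Altogether, at most $\#\mathcal P_0\,e^{\eta n}$ elements of $\mathcal P_{n/N}$ meet $Y$. The claim follows.

\smallskip
Cover the compact set $\{U\in\mathcal L\colon\max u\geq\chi\}$ by finitely many balls with centers $U^i=(u^i,w^i)$ in it and with the radii $\delta_i$ given by the claim. If $\sigma(s)\in X_\varphi(0)$ and $\bar\lambda_\gamma(\sigma(s))>\chi$, then $s\in X_n(U^i,\delta_i)$ for some $i$ and infinitely many $n$. By Lemma \ref{tree}(a), an element $\omega\in\mathcal P_{n/N}$ which meets $X_n(U^i,\delta_i)$ has length $O(e^{-n(\max u^i-\eta)})$. For $t'>t$, the sum of $|\omega|^{t'}$ over these elements is therefore
$$O\Big(\exp\big(-n((t'-t)\chi-P-5\eta-t'\eta)\big)\Big).$$
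If $t'>t+P/\chi$ and $\eta$ was chosen small enough, this is summable in $n$. The first inequality follows.

For the second inequality we work in one chart. Let $\Gamma_1$ and $\Gamma_2$ be the sets of unit vectors within angle $\pi/8$ of the two coordinate axes. Any linear map $B$ of the plane satisfies $\max_i\min_{v\in\Gamma_i}|Bv|\geq\|B\|/3$. So the set in question is contained in the union of the two Borel sets
$$Y_i=\Big\{x\in X_\varphi(0)\colon\limsup_{n\to\infty}\frac1n\log\min_{v\in\Gamma_i}|D_xf^nv|>\chi\Big\}.$$
Suppose that $\dim_HY_i>s>1$. Then $Y_i$ has a compact subset of positive and finite $s$-dimensional Hausdorff measure \cite[Theorem 4.10]{Fal}. By Marstrand's slicing theorem \cite[Theorem 10.10]{Mat}, in almost every direction some line meets this subset in dimension $s-1$. Take the direction in $\Gamma_i$. The first inequality gives $s-1\leq t+P/\chi$.
\end{proof}

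\subsection{Proof of Theorem A and the corollaries}\label{end}
The upper bounds in Theorem A follow from Proposition \ref{up} and \eqref{bowen}, by taking the union over $\chi=1,1/2,1/3,\ldots$

Let $0<t<F_\varphi(0)$. There are $\chi>0$ and $\mu_n\in\mathcal M^+(f)$ with $\int\varphi\,d\mu_n\to0$ and $h(\mu_n)\geq t\lambda(\mu_n)\geq t\chi$. Proposition \ref{low} applies to a subsequence and gives the lower bounds. In the transitive case, the orbit $O$ is homoclinically related to the orbit of $p$ by (S). By the inclination lemma, a curve which meets $W^s(p)$ transversely then meets $W^s(O)$ transversely. This proves Theorem A. \qed

\begin{proof}[Proof of Corollary \ref{srb}]
Take $\varphi=0$. Part (a) is then Theorem A(b). If $\mu$ is an SRB measure, Proposition \ref{low} with $\mu_n=\mu$ gives $\dim_H\{\bar\lambda\geq\lambda(\mu)\}=2$.

Conversely, suppose that $\dim_H\{\bar\lambda>\chi\}=2$. Proposition \ref{up} gives $P(t)\geq(1-t)\chi$ for $0<t<1$. So there is $\mu_t\in\mathcal M^+(f)$ with $h(\mu_t)-t\lambda(\mu_t)\geq(1-t)\chi/2$. Ruelle's inequality yields $\lambda(\mu_t)\geq\chi/2$, and $t\leq h(\mu_t)/\lambda(\mu_t)\leq1$. Let $t\to1$ along a suitable sequence and apply (C).
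\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\{\varphi_i\}$ be dense in the unit ball of $C(M)$, and let $\varphi=(2^{-i}(\varphi_i-\int\varphi_i\,d\mu))_{i\geq1}$, with values in $\ell^2$. Then $X_\varphi(0)$ is the set of generic points of $\mu$, and $\int\varphi\,d\mu_n\to0$ means that $\mu_n\to\mu$. By (C), $F_\varphi(0)=h(\mu)/\lambda(\mu)$. Apply Theorem A(b).
\end{proof}

\subsection{H\'enon maps}\label{henon}
We first transfer a H\'enon map $f$ to the torus. Put $B=\max|b_i|$, and choose $R$ so that $|p_i(x)|>(B+1)|x|+2$ for $|x|\geq R$. Let $V=[-R,R]^2$. Every bounded forward orbit eventually stays in the interior of $V$, together with its intermediate images under the factors of $f$. For orbits in $K$ this holds at all times.

Take $R'$ large and let $\mathbb T=\mathbb R/4R'\mathbb Z$. Choose smooth functions $\tilde p_i$ on $\mathbb T$ and diffeomorphisms $\tilde b_i$ of $\mathbb T$ which agree on $[-R,R]$ with $p_i$ and $y\mapsto b_iy$, and which satisfy
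$$|\tilde b_i|\leq BR+1,\qquad|\tilde p_i|\leq R'-BR-1\qquad\text{on }[-R',R'],$$
$$|\tilde p_i(x)|\geq(B+1)R+2\qquad\text{for }R\leq|x|\leq R'.$$
Let $\tilde f$ be the composition of the diffeomorphisms $(x,y)\mapsto(\tilde p_i(x)-\tilde b_i(y),x)$ of $\mathbb T^2$. It agrees with $f$ near $K$. Each factor maps $[-R',R']^2$ into itself, and maps the part where $|x|\geq R$ into the part where $|x|\geq R+1$. So an $\tilde f$-orbit starting in $V$ either stays in $V$ forever and is an $f$-orbit, or eventually stays at distance at least one from $V$. An orbit starting in $[-R',R']^2$ either enters $V$ or eventually stays at distance at least one from it.

Extend $\varphi|V$ continuously to $\mathbb T^2$, and adjoin ${\rm dist}(\cdot,V)$ to it as an extra coordinate with prescribed average zero. An ergodic measure of $\tilde f$ for which this coordinate has mean less than one is supported on $K$. So the spectrum $F$ is the same for $f$ and $\tilde f$. The level sets of the two maps are countable unions of iterates of one common set. Theorem B(a) now follows from Theorem A(b).

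Assume next that $f$ has maximal entropy, and extend it to $\mathbb C^2$. We use these facts from \cite{BLS}.
\begin{itemize}
\item All bounded complex orbits lie in $\mathbb R^2$.
\item For any two saddles $p,q$, the complex manifolds $W^u(p)$ and $W^s(q)$ have a transverse intersection. It has a bounded orbit, so it is a transverse intersection of the real manifolds.
\item The Green functions $G^\pm\geq0$ are continuous and plurisubharmonic. They satisfy $G^\pm\circ f^{\pm1}=d\,G^\pm$, vanish exactly at the points with bounded forward (respectively backward) orbit, and are pluriharmonic elsewhere. The function $\max\{G^+,G^-\}$ is proper.
\end{itemize}

\begin{lemma}\label{zero}
Every $\mu\in\mathcal M^+(f)$ satisfies $\lambda(\mu)\geq\log d$. For every saddle $p$ and every curve $\gamma\subset W^u(p)$, the set $\{x\in K\cap\gamma\colon\bar\lambda_\gamma(x)\leq0\}$ has Hausdorff dimension zero.
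\end{lemma}

\begin{proof}
Passing to an iterate, assume that $p$ is fixed, with unstable eigenvalue $\kappa>1$. Let $\psi\colon\mathbb C\to\mathbb C^2$ be an injective holomorphic parametrization of its complex unstable manifold, real on $\mathbb R$, with $f\psi(z)=\psi(\kappa z)$. The subharmonic function $g=G^+\circ\psi$ is symmetric about $\mathbb R$. Its zero set $Z=\psi^{-1}(K)$ is real, so $g$ is positive and harmonic in the upper half plane. For $a\in\mathbb R$ we have:
\begin{itemize}
\item[(i)] $g(a+iy)/y$ is non-increasing in $y>0$;
\item[(ii)] $\sup_{|z-a|\leq y}g(z)\leq Cg(a+iy)$, with an absolute constant $C$.
\end{itemize}
Item (i) is immediate from the Herglotz representation. For (ii), the area mean of each Poisson kernel over the upper half of the disc $|z-a|\leq2y$ is at most a constant times its value at $a+iy$. Combine this with symmetry and the sub-mean value inequality.

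By (i), $d\,g(i)=g(i\kappa)\leq\kappa g(i)$. So every saddle has unstable exponent at least $\log d$, and the first assertion follows from (K).

For $a\in Z$ and $n\geq0$, let $r_n=r_n(a)$ be the least $y>0$ with $g(a+iy)=d^{-n}$. It exists by (ii), since $g$ is unbounded. Put $\psi_{a,n}(z)=f^n\psi(a+r_nz)$. By (i) and (ii), $G^+\psi_{a,n}(z)\leq C\max\{1,|z|\}$, and $G^-\psi_{a,n}=0$. Also $G^+\psi_{a,n}(0)=0$ and $G^+\psi_{a,n}(i)=1$. So these maps form a normal family with no constant limit.

Item (i) gives $r_n\leq d^{-n}r_0$. Since $G^+\psi_{a,n}(ir_{n+1}/r_n)=1/d$, equicontinuity gives $r_{n+1}\geq cr_n$ with a uniform $c>0$. On bounded subsets of $Z$, the function $r_0$ is bounded away from zero and infinity. By normality and Hurwitz's theorem, there is an integer $q$ with the following property. For each $\tau>0$ there is $\delta>0$ such that each of the sets $\{|z|\leq1\colon|\psi_{a,n}'(z)|\leq\delta\}$ is covered by $q$ discs of radius $\tau$.

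The set in the statement is contained in the union of the $\psi$-images of the sets
$$Z_k=\{a\in Z\cap[-k,k]\colon|(f^n\psi)'(a)|\leq d^{n/2}\text{ for all }n\geq k\}.$$
Let $a\in Z_k$ and let $r>0$ be small. Choose $n$ with $r_{n+1}<r\leq r_n$; then $n\to\infty$ as $r\to0$, uniformly in $a$. If $a+r_nz\in Z_k$, then $|\psi_{a,n}'(z)|\leq r_0d^{-n/2}\leq\delta$. Hence $Z_k\cap[a-r,a+r]$ is covered by $q$ intervals of radius $2\tau r/c$ centered in $Z_k$. Iterating, we get $\dim_HZ_k\leq\log q/\log(c/2\tau)$. Let $\tau\to0$.
\end{proof}

By the first assertion of Lemma \ref{zero}, the right-hand side in Theorem B(b) equals $F_\varphi(0)$. Let $\gamma$ be a small unstable curve centered at $p$. Its iterates cover $W^u(p)$, so it suffices to compute the dimension of $K\cap\gamma\cap X_\varphi(0)$. The upper bound follows from Theorem A(a) for $\tilde f$ and the second assertion of Lemma \ref{zero}.

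For the lower bound, apply Proposition \ref{low} to $\tilde f$ and the extended observable. The orbit $O$ can be chosen with mean distance less than one from $V$, so it lies in $K$. The curve $\gamma$ meets $W^s(O)$ transversely along a heteroclinic orbit in $K$, which is also an orbit of $\tilde f$. The points of $\gamma$ produced by the proposition have average distance zero from $V$. Hence they never leave $V$, and they belong to $K$. This proves Theorem B. \qed

\begin{thebibliography}{99}

\bibitem{Ari} Y. Arima, Uniform hyperbolic approximation and conditional variational principle of the Birkhoff spectrum for smooth interval maps, arXiv:2611.40229.

\bibitem{BarIom} L. Barreira and G. Iommi, Multifractal analysis and phase transitions for hyperbolic and parabolic horseshoes, Israel J. Math. 181 (2011).

\bibitem{BarSau} L. Barreira and B. Saussol, Variational principles and mixed multifractal spectra, Trans. Amer. Math. Soc. 353 (2001).

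\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, Polynomial diffeomorphisms of $\mathbb C^2$. IV: The measure of maximal entropy and laminar currents, Invent. Math. 112 (1993).

\bibitem{BS02} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbb C^2$. VIII: Quasi-expansion, Amer. J. Math. 124 (2002).

\bibitem{BS04} E. Bedford and J. Smillie, Real polynomial diffeomorphisms with maximal entropy: Tangencies, Ann. of Math. 160 (2004).

\bibitem{Bur12} D. Burguet, Symbolic extensions in intermediate smoothness on surfaces, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{Bur24} D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, Invent. Math. 235 (2024).

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, Ann. of Math. 195 (2022).

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, Invent. Math. 230 (2022).

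\bibitem{BCS3} J. Buzzi, S. Crovisier and O. Sarig, Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms, arXiv:2201.03165.

\bibitem{Chu} Y. M. Chung, Birkhoff spectra for one-dimensional maps with some hyperbolicity, Stoch. Dyn. 10 (2010).

\bibitem{ChuTak} Y. M. Chung and H. Takahasi, Multifractal formalism for Benedicks--Carleson quadratic maps, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem{Fal} K. Falconer, Fractal Geometry, 2nd ed., Wiley, 2003.

\bibitem{Gel} K. Gelfert, Horseshoes for diffeomorphisms preserving hyperbolic measures, Math. Z. 283 (2016).

\bibitem{GPR} K. Gelfert, F. Przytycki and M. Rams, On the Lyapunov spectrum for rational maps, Math. Ann. 348 (2010).

\bibitem{JJOP} A. Johansson, T. Jordan, A. \"Oberg and M. Pollicott, Multifractal analysis of non-uniformly hyperbolic systems, Israel J. Math. 177 (2010).

\bibitem{KatHas} A. Katok and B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, with a supplement by A. Katok and L. Mendoza, Cambridge Univ. Press, 1995.

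\bibitem{KenYor} J. Kennedy and J. A. Yorke, Topological horseshoes, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{Man} A. Manning, A relation between Lyapunov exponents, Hausdorff dimension and entropy, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{Mat} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge Univ. Press, 1995.

\bibitem{MM} H. McCluskey and A. Manning, Hausdorff dimension for horseshoes, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem{PesWei} Y. Pesin and H. Weiss, The multifractal analysis of Birkhoff averages and large deviations, in: Global Analysis of Dynamical Systems, Inst. Phys., Bristol, 2001.

\bibitem{TakB} H. Takahasi, Birkhoff spectrum for H\'enon-like maps at the first bifurcation, arXiv:1502.00090.

\bibitem{TakL} H. Takahasi, Lyapunov spectrum for H\'enon-like maps at the first bifurcation, arXiv:1405.1813.

\bibitem{Yom} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

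\end{thebibliography}

\end{document}
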